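\documentclass[12pt,reqno]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Exp}{\mathrm{Exp}}

\title{Hydrodynamic limit of the multi-type TASEP\\ with class-dependent rates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the TASEP with $n$ classes of particles in which class $a$ overtakes class $b>a$ at rate $p_a-q_b$. For $n=3$ this is the two-species TASEP with arbitrary positive rates. The model has $n-1$ conserved densities, which in general do not decouple. We prove its hydrodynamic limit in Euler scaling for all times, including after shocks have formed, from any initial profile in which every class is present in every interval. The limit is given by a variational formula. If the initial densities are bounded below, it is a weak solution of a system of conservation laws of Temple class and satisfies Oleinik's entropy condition. For $n=3$ this system is the one predicted by Cantini and Zahra. The proof compares overtaking times with last-passage times, using an invariance property of queues in tandem.

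\smallskip\noindent
{\scshape Keywords:} multi-type TASEP, hydrodynamic limit, systems of conservation laws, last-passage percolation, Burke's theorem.

\noindent
{\scshape AMS Mathematics Subject Classification:} 60K35, 82C22, 35L65
\end{abstract}

\section{Introduction}

In the totally asymmetric simple exclusion process (TASEP), particles on $\ZZ$ jump one step to the right at rate 1 whenever the site there is empty. Rost \cite{rost} showed in 1981 that if space and time are scaled by the same large factor, the density started from a step follows Burgers' equation. Rezakhanlou \cite{rez} treated general profiles and a wide class of models, and Sepp\"al\"ainen \cite{sepp} derived such limits from last-passage percolation. These results hold for all times, whether or not shocks are present. They concern a single conserved quantity and rely on monotone couplings.

For models with several conserved quantities the corresponding problem is largely open. The relative entropy method of Yau \cite{yau} applies to such models when they have suitable product equilibria (T\'oth and Valk\'o \cite{tothvalko}), but only while the solution is smooth. Fritz and T\'oth \cite{fritztoth} went beyond the first shock for a two-component lattice gas leading to the Leroux system. They added a symmetric stirring whose rate diverges with the scaling parameter, and showed that all limit points are concentrated on entropy solutions. The usual multi-type TASEP, with all rates equal, does not face these difficulties, since it is a coupling of single-type processes.

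Here we consider the multi-type TASEP in which a particle of class $a$ swaps with a right neighbour of class $b>a$ at rate $p_a-q_b$. This family was introduced by Cantini \cite{cantini}. It contains the models of Karimipour \cite{karimipour} and of Lam and Williams \cite{lamwilliams}, the defect particle of Derrida and Evans \cite{derridaevans}, and the totally asymmetric case of the model of Arndt, Heinzel and Rittenberg \cite{ahr}. It also contains the lattice gas of \cite{fritztoth} without the stirring. In general, merging classes does not give a Markov process, and the equilibria are not product measures. For two species and holes, Cantini and Zahra \cite{cantinizahra} used currents computed by Bethe ansatz to write down the expected hydrodynamic equations. They solved the Riemann problem for these equations and compared the result with simulations. Exact asymptotics for the currents are known for special rates and initial conditions \cite{cghsu}.

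In this paper we prove the hydrodynamic limit for the whole family: for any number of classes, all positive rates of this form and all times. The essential assumption on the initial profile is that every class is present in every macroscopic interval, and this cannot be dropped. As far as we know, this is the first Euler limit through shocks, with general initial profiles and no added viscosity, for a lattice gas whose conservation laws are genuinely coupled.

Our argument shares the theme of parameter independence with the work of Martin and Schmidt \cite{martinschmidt}. They found that in the multi-type TASEP with sequential updates, the probabilities of overtaking events do not depend on the jump parameter. The reason comes from queues in tandem rather than from the local dynamics. For sublattice updates they also gave a Burke theorem for a queue whose rates change from step to step while its equilibrium law stays the same. We take overtaking as the basic observable, and use a standard form of Burke's theorem to show that it is insensitive to certain changes of rates. If the classes are split into a strong and a weak group, the passage of one group through the other is a last-passage percolation model whose row and column parameters are constantly being reshuffled, in a way that depends on the past. We show that the reshuffling does not change the law of the time that remains. Each of the $n-1$ possible splits then gives one equation for the limit, and together these equations determine it.

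Several ingredients are known. The interchangeability of exponential queues goes back to Weber \cite{weber}, and our Lemma \ref{interchange} is a case of the permutation invariance of Bates, Emrah, Martin, Sepp\"al\"ainen and Sorensen \cite{bemss}, who also prove it by the Burke property. The shape of inhomogeneous last-passage percolation is due to Emrah \cite{emrah}; see also \cite{ejs}. We include short proofs of the versions we need. Sorting times were related to last-passage times for the oriented swap process in \cite{bcgr}, and Maga and T\'oth \cite{magatoth} have recently studied sorting in a multispecies exclusion process.

Section 2 defines the model, its percolation representation and the currents. Section 3 states the results, which are proved in Section 4. In Section 5 we discuss profiles in which some class is absent.

\section{Model}

\subsection{Class-dependent rates}

Fix $n\ge2$ and real numbers $p_1,\dots,p_{n-1}$ and $q_2,\dots,q_n$ such that
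\[
p_a>q_b\qquad\text{whenever }a<b .
\]
The process $(\eta_t)_{t\ge0}$ takes values in $\{1,\dots,n\}^{\ZZ}$. If $\eta_t(i)=a<b=\eta_t(i+1)$, the two particles swap at rate $p_a-q_b$, and there are no other transitions. One may think of class $n$ as the holes. Let $\Lambda$ be the largest of the rates. The process can be built from independent Poisson clocks of rate $\Lambda$ on the bonds, a ring being accepted with probability $(p_a-q_b)/\Lambda$.

Two properties will be used throughout. Particles of the same class keep their order. A particle which is to the right of a particle of higher class stays to its right for ever.

We describe configurations by height functions. Let $H_a(0,0)=0$ and $H_a(i,0)-H_a(i-1,0)=\mathbf 1\{\eta_0(i)=a\}$. Let $H_a(i,t)$ be $H_a(i,0)$ minus the net number of particles of class $a$ that have moved from $i$ to $i+1$ by time $t$. Then $\sum_aH_a(i,t)=i$. Moreover, a particle of class $a$ that starts at site $j$ satisfies
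\begin{equation}\label{labels}
\text{its position at time $t$ is at most $i$}\iff H_a(j,0)\le H_a(i,t).
\end{equation}
For real $x$ we write $H_a(x,t)=H_a(\lfloor x\rfloor,t)$.

\subsection{Percolation representation}\label{perc}

Fix $k\in\{1,\dots,n-1\}$. We call particles of class at most $k$ \emph{rows}, and the others \emph{columns}. A \emph{word} is a finite sequence of classes. An \emph{active pair} in a word is a row immediately followed by a column, and the word is \emph{sorted} if it has no active pair. Consider the Markov chain on words in which each active pair $(a,b)$ swaps at rate $p_a-q_b$ and nothing else happens. Let $S_k(w)$ be the time this chain needs to sort $w$.

This is a last-passage time. Number the rows of $w$ from right to left and the columns from left to right. Call $(i,j)$ a \emph{cell} if row $i$ is to the left of column $j$. Give each cell an independent weight $\omega(i,j)\sim\Exp(p_a-q_b)$, where $a$ and $b$ are the classes of its row and column and $\Exp(\lambda)$ is the exponential law of rate $\lambda$. The times at which row $i$ passes column $j$ can be constructed by
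\begin{equation}\label{recursion}
G(i,j)=\max\{G(i-1,j),G(i,j-1)\}+\omega(i,j),
\end{equation}
with $G=0$ outside the cells. So $S_k(w)$ is the largest total weight of a set of cells which is a chain in the product order. In particular,
\begin{equation}\label{monotone}
\text{swapping an active pair or deleting a letter decreases $S_k$ stochastically,}
\end{equation}
since both operations only remove cells.

\subsection{Currents}\label{currents}

For $1\le k\le n-1$ let
\[
I_k=\Big(\max_{b>k}q_b,\ \min_{a\le k}p_a\Big).
\]
These intervals are non-empty, and both endpoints are non-increasing in $k$. For $z\in I_k$ define $c^k(z)\in\RR^n$ by
\[
c^k_a(z)=\frac1{p_a-z}\quad(a\le k),\qquad\qquad c^k_b(z)=-\frac1{z-q_b}\quad(b>k).
\]
Every entry has absolute value at least $1/\Lambda$. Every entry is increasing in $z$, with derivative equal to its square.

Let $\mathcal U$ be the set of probability vectors $\rho\in\RR^n$ such that for each $k$ the equation
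\begin{equation}\label{zdef}
c^k(z)\cdot\rho=0
\end{equation}
has a solution $z=z_k(\rho)$ in $I_k$. The solution is unique, and $\mathcal U$ contains all $\rho$ with positive entries. We have
\begin{equation}\label{zorder}
z_1(\rho)\ge z_2(\rho)\ge\dots\ge z_{n-1}(\rho).
\end{equation}
Indeed, if $z_k<z_{k+1}$ then both lie in $I_k\cap I_{k+1}$, and $0=c^k(z_k)\cdot\rho<c^k(z_{k+1})\cdot\rho\le c^{k+1}(z_{k+1})\cdot\rho=0$.

The \emph{current} $J(\rho)\in\RR^n$ is defined by the linear equations
\begin{equation}\label{Jdef}
\sum_aJ_a(\rho)=0,\qquad c^k(z_k(\rho))\cdot J(\rho)=1\quad(1\le k\le n-1).
\end{equation}
We show after Lemma \ref{alternating} that they have exactly one solution.

\section{Results}

We begin with a comparison that holds for every configuration and at every time. We then state the hydrodynamic limit, and finally describe the equations that it solves.

\subsection{Overtaking times}

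Fix $k$ and an initial configuration. Tag one particle of each class, at sites $\pi_1,\dots,\pi_n$, in such a way that
\[
\ell:=\max_{a\le k}\pi_a\ <\ r:=\min_{b>k}\pi_b .
\]
Select the particles of class $a$ in $[\pi_a,r]$ for each $a\le k$, and the particles of class $b$ in $[\ell,\pi_b]$ for each $b>k$. Reading the selected particles from left to right gives the \emph{word of the tags}. For $a\le k<b$ let $\tau_{ab}$ be the time at which the tag of class $a$ overtakes the tag of class $b$.

\begin{theorem}\label{sandwich}
Let $w$ be the word of the tags. For all $t\ge0$,
\[
\PP\Big[\min_{a\le k<b}\tau_{ab}>t\Big]\ \le\ \PP\big[S_k(w)>t\big]\ \le\ \PP\Big[\max_{a\le k<b}\tau_{ab}>t\Big].
\]
\end{theorem}

\begin{remark}
For $n=2$ this is the familiar identity between the TASEP and last-passage percolation. For larger $n$ the two bounds differ. They will be applied to tags that all meet at about the same time, and then both are sharp on the hydrodynamic scale.
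\end{remark}

\subsection{Hydrodynamic limit}

Let $h^0_1,\dots,h^0_n$ be increasing bijections of $\RR$ with $h^0_a(0)=0$ and $\sum_ah^0_a(x)=x$. They are 1-Lipschitz, and $\rho^0=(h^0)'$ is the initial density profile. We consider a sequence of processes, indexed by $L$, whose initial configurations satisfy
\begin{equation}\label{initial}
L^{-1}H^L_a(Lx,0)\to h^0_a(x)\quad\text{in probability, for all $a$ and $x$.}
\end{equation}
No local equilibrium is assumed.

For $X=(X_1\le\dots\le X_n)$ and $y\in\RR$, let $m(y)=m(y;X)$ be the vector with entries
\[
m_a(y)=h^0_a(y)-h^0_a(X_a).
\]
If $y\in[X_k,X_{k+1}]$, its first $k$ entries are non-negative and the others are non-positive. Define
\begin{equation}\label{Tdef}
T_k(X)=\max_{y\in[X_k,X_{k+1}]}\ \inf_{z\in I_k}\Bigg\{\sum_{a\le k}\frac{h^0_a(y)-h^0_a(X_a)}{p_a-z}+\sum_{b>k}\frac{h^0_b(X_b)-h^0_b(y)}{z-q_b}\Bigg\}.
\end{equation}
The expression in braces is $c^k(z)\cdot m(y)$.

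\begin{theorem}\label{hydro}
For every $x\in\RR$ and $t>0$ there is exactly one $X=(X_1\le\dots\le X_n)$ such that $\sum_ah^0_a(X_a)=x$ and, for $1\le k\le n-1$,
\begin{equation}\label{lax}
T_k(X)\ge t,\qquad\text{with equality if }X_k<X_{k+1}.
\end{equation}
Put $h_a(x,t)=h^0_a(X_a)$ and $h_a(x,0)=h^0_a(x)$. Then $h$ is Lipschitz, and under \eqref{initial}
\[
L^{-1}H^L_a(Lx,Lt)\to h_a(x,t)
\]
in probability, uniformly on compact subsets of $\RR\times[0,\infty)$.
\end{theorem}

In particular the number of particles of class $a$ in $[Lx,Lx']$ at time $Lt$, divided by $L$, converges to $h_a(x',t)-h_a(x,t)$.

\begin{remark}
The point $X_a$ is the starting position of the particles of class $a$ that reach $x$ at time $t$. For $n=2$, \eqref{lax} is the Hopf--Lax formula, written for passage times as in \cite{sepp}.
\end{remark}

\subsection{The limiting equations}

Suppose now that $\rho^0_a\ge\delta$ almost everywhere, for all $a$ and some $\delta>0$. Let $K_k=[z_k^-,z_k^+]$ be the smallest closed interval containing the essential range of $z_k(\rho^0)$. It is a compact subset of $I_k$.

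\begin{theorem}\label{pde}
Under this assumption equality holds in \eqref{lax} for every $k$, and $\rho=\partial_xh$ has the following properties.
\begin{itemize}
\item[(a)] Almost everywhere $\rho\in\mathcal U$, $z_k(\rho)\in K_k$ for all $k$, and $\partial_th=-J(\rho)$. Hence $\rho$ is a weak solution of
\begin{equation}\label{system}
\partial_t\rho_a+\partial_xJ_a(\rho)=0\quad(1\le a\le n),\qquad\rho(\cdot,0)=\rho^0 .
\end{equation}
\item[(b)] There is a constant $C$, depending only on the rates and on $\delta$, such that for every $k$, every $t>0$ and almost all $x<x'$,
\begin{equation}\label{oleinik}
z_k(\rho(x',t))-z_k(\rho(x,t))\le C\,\frac{x'-x}{t}.
\end{equation}
\end{itemize}
\end{theorem}

\begin{remark}
Differentiating \eqref{zdef} and \eqref{Jdef} shows that smooth solutions of \eqref{system} satisfy
\[
\partial_tz_k+\lambda_k\partial_xz_k=0,\qquad\lambda_k=\frac{\sum_ac^k_a(z_k)^2J_a}{\sum_ac^k_a(z_k)^2\rho_a}.
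\]
So the $z_k$ are Riemann invariants. Their level sets are hyperplanes, which is the defining feature of the class of Temple \cite{temple}. Inequality \eqref{oleinik} is Oleinik's entropy condition; it allows the invariants to jump in one direction only. For uniqueness of weak solutions under conditions of this kind, in the strictly hyperbolic case, see \cite{bressangoatin}. We neither use nor prove such a statement. The limit is singled out by \eqref{lax}, also where strict hyperbolicity fails.
\end{remark}

\begin{remark}[Two species]
Let $n=3$, and let the pairs $(1,3)$, $(2,3)$ and $(1,2)$ swap at rates $1$, $\alpha$ and $\beta$, for any $\alpha,\beta>0$. This is the case $p_1=1$, $p_2=\alpha$, $q_2=1-\beta$, $q_3=0$. With $v=z_1+z_2-1$, one checks by substitution that the solution of \eqref{Jdef} is
\[
J_1=\rho_1v+(1-z_1)(1-z_2),\qquad J_2=\rho_2v,\qquad J_3=\rho_3v-z_1z_2 .
\]
These are the currents of \cite{cantinizahra}, whose variables are $z_2$ and $1-z_1$.
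\end{remark}

\begin{remark}[The Leroux system]
Suppose that the rates are $p_a-p_b$, with $p_1>\dots>p_n$. Then \eqref{Jdef} gives $J_a=\rho_a(p_a-\sum_bp_b\rho_b)$. For $p=(1,0,-1)$, the variables $\sigma=\rho_2$ and $u=\rho_3-\rho_1$ satisfy
\[
\partial_t\sigma+\partial_x(\sigma u)=0,\qquad\partial_tu+\partial_x(\sigma+u^2)=0 .
\]
This is the system of \cite{fritztoth}. It is obtained here without stirring, and the whole sequence converges to a deterministic limit.
\end{remark}

\section{Proofs}

\subsection{Overtaking times}

We use Burke's theorem in the following standard form (see for example \cite{bcs}).

\begin{lemma}\label{burke}
Let $A\sim\Exp(\lambda)$, $B\sim\Exp(\mu)$ and $\omega\sim\Exp(\lambda+\mu)$ be independent. Then $\big(\omega+(A-B)^+,\ \omega+(B-A)^+,\ \min\{A,B\}\big)$ has the same law as $(A,B,\omega)$.
\end{lemma}

\begin{proof}
The variables $A-B$, $\min\{A,B\}$ and $\omega$ are independent, and the last two have the same law. The map fixes the first and exchanges the other two.
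\end{proof}

\begin{lemma}\label{interchange}
Exchanging two adjacent letters of $w$ which are both rows, or both columns, does not change the law of $S_k(w)$.
\end{lemma}

\begin{proof}
By transposition it suffices to consider rows, say rows $i$ and $i+1$. Since they are adjacent in $w$, they have cells in the same columns. Renumber these columns $1,\dots,N$, and let $q_{(1)},\dots,q_{(N)}$ be their parameters. Write $V_j=G(i-1,j)$, $A_j=G(i,j)$ and $B_j=G(i+1,j)$, and let $\alpha_j$ and $\beta_j$ be the weights in rows $i$ and $i+1$. Then $A_0=B_0=0$ and
\begin{equation}\label{tandem}
A_j=\max\{A_{j-1},V_j\}+\alpha_j,\qquad B_j=\max\{B_{j-1},A_j\}+\beta_j .
\end{equation}
The time $S_k(w)$ is a function of $(B_j)$ and the weights in later rows. So it is enough to show that the law of $(B_j)$ given $(V_j)$ is symmetric in the parameters of the two rows.

We may suppose that $\alpha_j\sim\Exp(p'-q_{(j)})$ and $\beta_j\sim\Exp(p-q_{(j)})$ with $p<p'$. The rates depend on $j$, but their difference does not. Take an independent $\gamma_N\sim\Exp(p'-p)$, and for $j=N,\dots,1$ define
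\[
\tilde\alpha_j=\alpha_j+(\beta_j-\gamma_j)^+,\qquad\gamma_{j-1}=\alpha_j+(\gamma_j-\beta_j)^+,\qquad\tilde\beta_j=\min\{\beta_j,\gamma_j\}.
\]
By Lemma \ref{burke} and downward induction, the new weights are independent, with $\tilde\alpha_j\sim\Exp(p-q_{(j)})$ and $\tilde\beta_j\sim\Exp(p'-q_{(j)})$. Define $\tilde A_j$ and $\tilde B_j$ from them by \eqref{tandem}. We claim that
\[
\tilde A_j=\max\{A_j,\,B_j-\gamma_j\},\qquad\tilde B_j=B_j .
\]
This holds for $j=0$. Assume it for $j-1$ and put $W=\max\{A_{j-1},V_j\}$. Then $A_j=W+\alpha_j$ and $B_j=\max\{W+\alpha_j,B_{j-1}\}+\beta_j$. Using $\tilde\alpha_j-\gamma_{j-1}=\beta_j-\gamma_j$ we get
\[
\tilde A_j=\max\big\{W+\alpha_j+(\beta_j-\gamma_j)^+,\ B_{j-1}+\beta_j-\gamma_j\big\}=\max\{A_j,\,B_j-\gamma_j\}.
\]
Since $(\beta_j-\gamma_j)^++\tilde\beta_j=\beta_j$, it follows that
\[
\tilde B_j=\max\big\{W+\alpha_j+(\beta_j-\gamma_j)^+,\ B_{j-1}+(\beta_j-\gamma_j)^+\big\}+\tilde\beta_j=B_j .\qedhere
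\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{sandwich}]
For a word $v$ let $u(v,t)=\PP[S_k(v)>t]$. Then $u(v,0)$ is $0$ if $v$ is sorted and $1$ otherwise. For an active pair $e$, let $\lambda_e$ be its rate and $v^e$ the word after the swap. The backward equation is
\begin{equation}\label{backward}
\partial_tu(v,t)=\sum_e\lambda_e\big[u(v^e,t)-u(v,t)\big],
\end{equation}
and each term of the sum is non-positive by \eqref{monotone}. Both processes below involve finitely many particles and have bounded jump rates, so Dynkin's formula applies.

For the second inequality, follow the particles selected at time $0$, and let $v_s$ be the word they form at time $s$. It changes only when two of them swap, and they are then adjacent in $v_s$. If they are both rows or both columns, $u$ is unchanged by Lemma \ref{interchange}. An active pair $e$ swaps at rate $\lambda_e$ if its particles occupy neighbouring sites, and at rate $0$ otherwise. By \eqref{backward}, the drift of $u(v_s,t-s)$ is therefore
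\[
\sum_{e\text{ not at neighbouring sites}}\lambda_e\big[u(v_s,t-s)-u(v_s^e,t-s)\big]\ \ge\ 0 .
\]
Hence $\PP[v_t\text{ is not sorted}]\ge u(w,t)$. Each selected row stays weakly to the right of the tag of its class, and each selected column weakly to the left of the tag of its class. So $v_t$ is sorted if all $\tau_{ab}\le t$, and the inequality follows.

For the first inequality let $\tau=\min_{a\le k<b}\tau_{ab}$. For $s<\tau$, let $v_s$ now be the word of the tags in the configuration $\eta_s$, with $\ell$ and $r$ computed at time $s$. A row belongs to it if and only if it is weakly to the right of the tag of its class and to the left of all column tags. The condition for columns is symmetric. Thus no particle ever joins the word. A particle leaves it only by swapping with a tag of the opposite kind, and this is the swap of an active pair.

Every active pair of $v_s$ occupies neighbouring sites. Indeed, all columns of $v_s$ lie to the right of the row at $\ell$, and all rows lie to the left of the column at $r$. So an active pair lies in $[\ell,r]$, and every particle in $[\ell,r]$ belongs to $v_s$.

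Put $Y_s=u(v_s,t-s)$ for $s<\tau$ and $Y_s=0$ for $s\ge\tau$. Each active pair $e$ swaps at rate $\lambda_e$. By \eqref{monotone}, $Y$ then jumps to a value at most $u(v_s^e,t-s)$. All other transitions leave $Y$ unchanged, by Lemma \ref{interchange}. So $Y$ is a supermartingale by \eqref{backward}. Since $v_t$ is not sorted when $t<\tau$, we have $Y_t=\mathbf 1\{\tau>t\}$, and $\PP[\tau>t]\le u(w,t)$.
\end{proof}

\subsection{Hydrodynamic limit}

It is enough to treat deterministic initial configurations, by passing to subsequences and conditioning. The convergence in \eqref{initial} is then locally uniform.

Let $C_k$ be the cone of vectors whose first $k$ entries are non-negative and whose other entries are non-positive. On $C_k$ put
\[
\Gamma_k(m)=\inf_{z\in I_k}c^k(z)\cdot m .
\]
As an infimum of linear functions, $\Gamma_k$ is upper semicontinuous. It is also lower semicontinuous: if $m'\to m$ in $C_k$, then $|m'_a|\ge(1-o(1))|m_a|$ for all $a$, so $\Gamma_k(m')\ge(1-o(1))\Gamma_k(m)$. Hence the maximum in \eqref{Tdef} is attained and $T_k$ is continuous.

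\begin{lemma}\label{lln}
Let $X_1\le\dots\le X_n$ with $X_k<X_{k+1}$. In the $L$th initial configuration take tags with $\pi_a/L\to X_a$, and let $w^L$ be their word. Then $S_k(w^L)/L\to T_k(X)$ in probability.
\end{lemma}

\begin{proof}
\emph{Upper bound.} The time $S_k(w^L)$ is a maximum over $O(L)$ active pairs. The term for a pair at sites $i,i+1$ is the last-passage time across the rectangle formed by the rows of $w^L$ at sites $\le i$ and the columns at sites $>i$. Uniformly in $i$, this rectangle has $L|m_a(i/L)|+o(L)$ lines of class $a$, and $i/L$ is within $o(1)$ of $[X_k,X_{k+1}]$.

Take $z\in I_k$, and extend \eqref{recursion} on such a rectangle by boundary values with independent increments. Let $G(i',0)-G(i'-1,0)\sim\Exp(p_a-z)$ if row $i'$ has class $a$, and $G(0,j)-G(0,j-1)\sim\Exp(z-q_b)$ if column $j$ has class $b$. This can only increase the value at the far corner. Applying Lemma \ref{burke} cell by cell shows that the increments along the last row are again independent, with laws $\Exp(z-q_b)$. So the value at the far corner is the sum of two variables, each a sum of $O(L)$ independent exponentials, with total mean $L\,c^k(z)\cdot m(i/L)+o(L)$. For each $\epsilon>0$, it exceeds its mean by $\epsilon L$ with probability exponentially small in $L$.

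By compactness there is a finite set of values of $z$ such that, for each $y$ in a neighbourhood of $[X_k,X_{k+1}]$, one of them has $c^k(z)\cdot m(y)<T_k(X)+\epsilon$. A union bound completes this part.

\emph{Lower bound.} Fix $y\in(X_k,X_{k+1})$ and put $m=m(y)$. No entry of $m$ vanishes, so the infimum in $\Gamma_k(m)$ is attained at some $z\in I_k$. There
\[
\sum_{a\le k}\frac{m_a}{(p_a-z)^2}=\sum_{b>k}\frac{|m_b|}{(z-q_b)^2}.
\]
The terms on the two sides give two partitions of the same interval into consecutive subintervals. Let $s_{ab}$ be the length of the overlap of the subintervals for $a\le k$ and $b>k$.

Delete from $w^L$ the rows to the right of $Ly$ and the columns to its left. By Lemma \ref{interchange} we may arrange the remaining rows, and the remaining columns, in order of class. The resulting rectangle contains a block for each $(a,b)$ with $s_{ab}>0$, having
\[
Ls_{ab}(p_a-z)^2+o(L)\text{ rows of class $a$ and }Ls_{ab}(z-q_b)^2+o(L)\text{ columns of class $b$},
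\]
and these blocks follow one another in the product order. By Rost's theorem \cite{rost}, the last-passage time across a $\lfloor\mu L\rfloor\times\lfloor\nu L\rfloor$ rectangle of independent $\Exp(\lambda)$ weights, divided by $L$, tends to $(\sqrt\mu+\sqrt\nu)^2/\lambda$ in probability. So the block $(a,b)$ contributes $Ls_{ab}(p_a-q_b)+o(L)$. Finally,
\[
\sum_{a\le k<b}s_{ab}\big[(p_a-z)+(z-q_b)\big]=c^k(z)\cdot m=\Gamma_k(m).
\]
By continuity, the supremum of $\Gamma_k(m(y))$ over the open interval is $T_k(X)$.
\end{proof}

We turn to uniqueness. Call $k$ a \emph{sign change} of $d\in\RR^n$ if $d_k\ne0$ and the next non-zero entry exists and has the opposite sign.

\begin{lemma}\label{alternating}
Let $k_1<\dots<k_R$ be the sign changes of $d$, with $R\ge1$, and let $\varepsilon_j$ be the sign of $d_{k_j}$. If $\zeta_j\in I_{k_j}$ and $\zeta_1\ge\dots\ge\zeta_R$, then
\[
\sum_{j=1}^R\varepsilon_j\,c^{k_j}(\zeta_j)\cdot d\ \ge\ |d_{k_R}|/\Lambda .
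\]
\end{lemma}

\begin{proof}
Put $k_0=0$ and $k_{R+1}=n$. For $k_i<a\le k_{i+1}$ we have $d_a=(-1)^i\varepsilon_1|d_a|$. So the coefficient of $|d_a|$ on the left is
\[
\sum_{j=i+1}^R\frac{(-1)^{j-i-1}}{p_a-\zeta_j}+\sum_{j=1}^{i}\frac{(-1)^{i-j}}{\zeta_j-q_a}.
\]
Read the first sum upwards from $j=i+1$ and the second downwards from $j=i$. Each is alternating, starts with a positive term, and has terms of non-increasing size. Hence both are non-negative. For $a=k_R$ the first sum has a single term, which is at least $1/\Lambda$.
\end{proof}

A non-zero vector whose entries sum to zero has a sign change. So by \eqref{zorder} and Lemma \ref{alternating}, the homogeneous version of \eqref{Jdef} has only the zero solution, and $J(\rho)$ is well defined.

\begin{proposition}\label{unique}
Suppose that $X$ and $\tilde X$ both satisfy \eqref{lax} for all $k$, with the same $t$. Then the vector $d$ with entries $d_a=h^0_a(X_a)-h^0_a(\tilde X_a)$ has no sign change.
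\end{proposition}

\begin{proof}
Write $\tilde m(y)=m(y;\tilde X)=m(y)+d$. Suppose that $d$ has sign changes $k_1<\dots<k_R$, and fix $\epsilon>0$ smaller than $|d_a|/(n\Lambda)$ for all $a$ with $d_a\ne0$.

Let $k=k_j$, and suppose that $\varepsilon_j=1$. Then $\tilde X_k<X_k\le X_{k+1}\le\tilde X_{k+1}$. Hence $T_k(\tilde X)=t\le T_k(X)$. Let $y_j$ attain the maximum in $T_k(X)$. It also lies in $[\tilde X_k,\tilde X_{k+1}]$, so there is $\zeta_j\in I_k$ with
\begin{equation}\label{pair}
c^k(\zeta_j)\cdot\tilde m(y_j)\le t+\epsilon,\qquad\text{while}\qquad c^k(z)\cdot m(y_j)\ge t\ \text{ for all }z\in I_k .
\end{equation}
If $\varepsilon_j=-1$, define $y_j$ and $\zeta_j$ in the same way with $X$ and $\tilde X$ exchanged. In both cases
\begin{equation}\label{small}
\varepsilon_j\,c^{k_j}(\zeta_j)\cdot d\le\epsilon .
\end{equation}

We claim that $\zeta_j\ge\zeta_{j+1}$. By symmetry assume that $\varepsilon_j=1$. Write $k,y,\zeta$ for the quantities with index $j$, and $k',y',\zeta'$ for those with index $j+1$. Then
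\[
y\le X_a\le\tilde X_a\le y'\qquad\text{for }k<a\le k' .
\]
Suppose that $\zeta<\zeta'$. The endpoints of the intervals $I_k$ are non-increasing in $k$, so both numbers lie in $I_k\cap I_{k'}$. From \eqref{pair} and its counterpart for $j+1$,
\begin{equation}\label{four}
c^{k'}(\zeta')\cdot m(y')-c^k(\zeta')\cdot m(y)-c^{k'}(\zeta)\cdot\tilde m(y')+c^k(\zeta)\cdot\tilde m(y)\le2\epsilon .
\end{equation}
A class $a\notin(k,k']$ contributes
\[
\big(c^k_a(\zeta')-c^k_a(\zeta)\big)\big(h^0_a(y')-h^0_a(y)\big)\ge0
\]
to the left-hand side. A class $a\in(k,k']$ contributes
\[
\left[\frac{\tilde m_a(y')+|d_a|}{p_a-\zeta'}-\frac{\tilde m_a(y')}{p_a-\zeta}\right]+\left[\frac{|m_a(y)|+|d_a|}{\zeta-q_a}-\frac{|m_a(y)|}{\zeta'-q_a}\right]\ \ge\ \frac{2|d_a|}{\Lambda}.
\]
Since $d_{k'}\ne0$, this contradicts \eqref{four}, and the claim is proved.

Now Lemma \ref{alternating} and \eqref{small} give $|d_{k_R}|/\Lambda\le R\epsilon$, contrary to the choice of $\epsilon$.
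\end{proof}

\begin{proof}[Proof of Theorem \ref{hydro}]
If two solutions have the same $x$, then $\sum_ad_a=0$. So $d=0$ by Proposition \ref{unique}, which proves uniqueness.

Fix $(x,t)$, and let $N^L=L^{-1}H^L(Lx,Lt)$. The heights at a site change only when the clock of the bond to its right rings, so the sequence $N^L$ is tight. Pass to a subsequence along which it converges in law, and let $N$ be any point in the support of the limit. Then $\sum_aN_a=x$. Define $X_a$ by $h^0_a(X_a)=N_a$. We show that $X$ is ordered and satisfies \eqref{lax}.

Given $\epsilon>0$, choose particles $\pi_a^-$ and $\pi_a^+$ of class $a$ that start at $L(X_a-\epsilon)+o(L)$ and $L(X_a+\epsilon)+o(L)$. They exist because $h^0_a$ is strictly increasing. Let $E_L$ be the event that at time $Lt$ all the $\pi_a^-$ are at sites $\le Lx$ and all the $\pi_a^+$ are at sites $>Lx$. By \eqref{labels}, for large $L$ this event occurs whenever $N^L$ is in a small fixed neighbourhood of $N$. Hence
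\[
\liminf_L\PP[E_L]>0 .
\]

Suppose that $X_a>X_b$ for some $a<b$. For small $\epsilon$, the particle $\pi_a^-$ starts to the right of $\pi_b^+$, and on $E_L$ it ends to its left. This is impossible, so $X_1\le\dots\le X_n$.

For real $s$, let $X^s$ be obtained from $X$ by subtracting $s$ from the first $k$ entries and adding $s$ to the others. Use as tags the $\pi_a^-$ with $a\le k$ and the $\pi_b^+$ with $b>k$. On $E_L$ no row tag has overtaken a column tag by time $Lt$. By Theorem \ref{sandwich}, $\liminf\PP[S_k(w^L)>Lt]>0$, and then Lemma \ref{lln} gives $T_k(X^\epsilon)\ge t$.

If $X_{k+1}-X_k>2\epsilon$, use instead the $\pi_a^+$ with $a\le k$ and the $\pi_b^-$ with $b>k$. On $E_L$ every row tag has overtaken every column tag by time $Lt$. So $\liminf\PP[S_k(w^L)\le Lt]>0$, and $T_k(X^{-\epsilon})\le t$. Letting $\epsilon\to0$ in the two bounds proves \eqref{lax}.

Configurations satisfying \eqref{initial} exist; for instance, give site $i$ class $a$ with probability $L\big(h^0_a(i/L)-h^0_a((i-1)/L)\big)$, independently. So a solution of \eqref{lax} exists. By uniqueness, every subsequential limit of $N^L$ is the point mass at $h(x,t)$.

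Finally, $H_a$ changes by $0$ or $1$ from one site to the next, and its variation in time at a fixed site is bounded by a Poisson process of rate $\Lambda$. Hence $h_a$ is non-decreasing and 1-Lipschitz in $x$, and $\Lambda$-Lipschitz in $t$. The same bounds extend the convergence from a finite grid to a compact set.
\end{proof}

\subsection{The limiting equations}

For a non-zero vector $m$ in one of the cones $C_k$, put
\[
F_m(z)=\sum_{a:\,m_a>0}\frac{m_a}{p_a-z}+\sum_{b:\,m_b<0}\frac{|m_b|}{z-q_b},\qquad z\in I(m)=\Big(\max_{b:\,m_b<0}q_b,\ \min_{a:\,m_a>0}p_a\Big),
\]
where an empty maximum is $-\infty$ and an empty minimum is $+\infty$. This function is strictly convex. If $m\in C_k$, then $I_k\subset I(m)$ and $F_m(z)=c^k(z)\cdot m$ on $I_k$.

Let $X$ be the solution for $(x,t)$. Any $y\in(X_1,X_n)$ lies in some $[X_j,X_{j+1}]$ with $X_j<X_{j+1}$. So \eqref{lax} gives
\begin{equation}\label{sub}
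\inf_{I(m(y))}F_{m(y)}\le t\qquad\text{for }X_1<y<X_n .
\end{equation}
From now on the initial densities are bounded below by $\delta$.

\begin{lemma}\label{interior}
Let $y$ attain the maximum in $T_k(X)$, and put $m=m(y)$. There is $\zeta\in K_k$ with $F_m'(\zeta)=0$ and $F_m(\zeta)=t$. In particular $T_k(X)=t$.
\end{lemma}

\begin{proof}
We have $F_m\ge t$ on $I_k$, so $m\ne0$. Let $\zeta$ be the minimiser of $F_m$ on the closure of $I_k$, where $F_m$ is extended by its limits at the endpoints.

Suppose that $\zeta>z_k^+$, and pick $z'\in(z_k^+,\zeta)$. Then $F_m(z')>t$, and by convexity $F_m$ is decreasing on the part of $I(m)$ to the left of $\zeta$. So $m$ has a negative entry, and there is $j\ge k$ with $X_j\le y<X_{j+1}$. Let $y'\downarrow y$ and put $m'=m(y')$. Both $m$ and $m'$ lie in $C_j$. For $z\in I_j$ with $z\le z'$ we have, uniformly in $z$,
\[
F_{m'}(z)\ge(1-o(1))F_m(z)\ge(1-o(1))F_m(z').
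\]
If $z\in I_j$ and $z>z'$, then also $z\in I_k$. By \eqref{zorder}, $z_j(\rho^0)\le z_k^+$ almost everywhere, and $c^j(z)\cdot\rho^0$ has derivative at least $\Lambda^{-2}$ in $z$. Therefore
\[
F_{m'}(z)=F_m(z)+\int_y^{y'}c^j(z)\cdot\rho^0(s)\,ds\ \ge\ t+\Lambda^{-2}(z'-z_k^+)(y'-y).
\]
Thus $\Gamma_j(m')>t$ for $y'$ close to $y$, which contradicts \eqref{lax}. So $\zeta\le z_k^+$. The symmetric argument, with $y'\uparrow y$, gives $\zeta\ge z_k^-$.

Hence $\zeta\in I_k$ and $F_m'(\zeta)=0$. It follows that $m$ has entries of both signs, so $X_1<y<X_n$. It also follows that $\zeta$ minimises $F_m$ on all of $I(m)$. Now \eqref{sub} gives $F_m(\zeta)\le t$.
\end{proof}

For each $(x,t)$ and $k$ choose such a maximiser $y$, and write $\zeta_k(x,t)$ for the corresponding $\zeta$. Constants below depend only on the rates and on $\delta$.

\begin{lemma}\label{touch}
There are $\epsilon,C>0$ with the following property. If $\Delta=|x'-x|+|t'-t|\le\epsilon t$, then there is $z\in I_k$ with $|z-\zeta_k(x,t)|\le C\Delta/t$ and
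\begin{equation}\label{touching}
c^k(z)\cdot\big(h(x',t')-h(x,t)\big)+t'-t\ \ge\ 0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $y$ and $\zeta$ be those chosen for $(x,t)$. Put $m=h^0(y)-h(x,t)$ and $m'=h^0(y)-h(x',t')$. Let $\bar m\in C_k$ be obtained from $m'$ by replacing with $0$ every entry that has the wrong sign for $C_k$. Since $h$ is Lipschitz and $m\in C_k$, we have $\|\bar m-m\|_1\le\|m'-m\|_1\le C\Delta$.

The point $\zeta$ lies in a fixed compact subset of $I_k$, and $F_m(\zeta)=t$. So $\|m\|_1\ge t/C$, and $\|\bar m\|_1\ge t/(2C)$ if $\epsilon$ is small. Thus on $I_k$ we have $F_{\bar m}''\ge2\Lambda^{-3}\|\bar m\|_1\ge\kappa t$ for some $\kappa>0$. Also $|F_{\bar m}'(\zeta)|\le C\Delta$, since $F_m'(\zeta)=0$. For small $\epsilon$ it follows that $F_{\bar m}$ has a critical point $z\in I_k$ with $|z-\zeta|\le C\Delta/t$. This point minimises $F_{\bar m}$ on $I(\bar m)$.

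In particular $\bar m$ has entries of both signs, and so does $m'$. Hence \eqref{sub} applies at $(x',t')$ with this $y$. Since $F_{\bar m}\le F_{m'}$ on $I(m')\subset I(\bar m)$, we obtain
\[
c^k(z)\cdot m'\ \le\ c^k(z)\cdot\bar m=F_{\bar m}(z)\ \le\ \inf_{I(m')}F_{m'}\ \le\ t' .
\]
On the other hand $c^k(z)\cdot m\ge t$. Subtracting gives \eqref{touching}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pde}]
Equality in \eqref{lax} is part of Lemma \ref{interior}. Suppose that $\rho=\partial_xh$ exists at $(x,t)$. Take $t'=t$ in \eqref{touching}, divide by $|x'-x|$, and let $x'\to x$ from each side. This gives $c^k(\zeta_k)\cdot\rho=0$. So $\rho\in\mathcal U$ and $z_k(\rho)=\zeta_k(x,t)\in K_k$. If $\partial_th$ also exists, the same argument with $x'=x$ gives $c^k(\zeta_k)\cdot\partial_th=-1$. Since $\sum_a\partial_th_a=0$, the vector $-\partial_th$ solves \eqref{Jdef}. As $h$ is Lipschitz up to $t=0$, this proves (a).

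For (b), let $0<x'-x\le\epsilon t$ and put $d=h(x',t)-h(x,t)$. This vector is non-negative and non-zero, so $c^k(z)\cdot d$ is strictly increasing in $z$. Apply Lemma \ref{touch} once from $(x,t)$ and once from $(x',t)$. We get $z$ and $z'$, within $C(x'-x)/t$ of $\zeta_k(x,t)$ and $\zeta_k(x',t)$ respectively, such that
\[
c^k(z')\cdot d\ \le\ 0\ \le\ c^k(z)\cdot d .
\]
Hence $z'\le z$, and $\zeta_k(x',t)-\zeta_k(x,t)\le2C(x'-x)/t$. Subdividing the interval extends this to all $x<x'$.
\end{proof}

\section{Vanishing densities}

We close with an example showing that the heights $h^0_a$ must be assumed strictly increasing. Take $n=3$, $p_1=\frac14$, $p_2=1$ and $q_2=q_3=0$. Give the sites class 2 or 3 independently, with probability $\frac12$ each. This is a stationary TASEP, and the rescaled height of class 2 converges to $x/2-t/4$. At $x=t/4$ this equals $-t/8$.

Now put a single particle of class 1 at the origin. The macroscopic initial profile is unchanged. The new particle jumps to the right at rate $\frac14$, whatever its neighbour is, and is never overtaken. So $H_2$ is non-decreasing along its path, and any limit of the rescaled height at $x=t/4$ is non-negative. Thus, when a class has density zero on an interval, the macroscopic profile need not determine the evolution.

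Theorem \ref{sandwich} remains valid for such configurations, so it may be possible to describe their limits in terms of the profile together with the positions of the isolated particles. Our argument does not give convergence to local equilibrium. It also uses total asymmetry in an essential way, and we do not know how to treat a model in which overtaking can be reversed.

\end{document}
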